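\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{mtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\rv}{\operatorname{rv}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\lau}[1]{(\!(#1)\!)}
\newcommand{\eps}{\varepsilon}

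\title{Local uniformization for valued fields with an endomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local uniformization theorem for $\omega$-increasing valued difference fields of residue characteristic zero. The endomorphism need not be onto, on the field, on the residue field or on the value group. Specializing to the Frobenius, we obtain local uniformization, in every dimension and along every valuation, for varieties defined by polynomials of bounded degree in $X,X^q,\dots,X^{q^N}$ over a perfect field whose characteristic is large in terms of the bound. For equations of this kind, Hilbert's tenth problem over $\F_p\lau{t}$ with coefficients in $\F_p(t)$ is decidable.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Valued fields in positive characteristic}
Given a variety $V$ and a valuation of its function field centered on $V$, \emph{local uniformization} asks for a birational morphism $W\to V$ such that the valuation is centered at a smooth point of $W$. Zariski \cite{Zar40} proved it in characteristic zero. In characteristic $p$ it is known in dimension at most three (\cite{Abh56}, \cite{CP19}), for Abhyankar valuations (\cite{KK05}), and after enlarging the function field (\cite{dJ96}, \cite{Tem13}). Spreading out from characteristic zero also gives it when $p$ is large compared with the number of variables and the degrees of the equations. That range, however, excludes the singularities that make the problem hard, whose multiplicity is at least $p$ (see for instance \cite{HP19}).

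The same problem stands in the way of model theory. Hilbert's tenth problem over $\F_p\lau{t}$, for equations and inequations, is decidable if the coefficients lie in $\F_p$ (\cite{AF16}). With coefficients in $\F_p(t)$, decidability is known under resolution of singularities (\cite{DS03}), under a consequence of local uniformization (\cite{ADF23}), and unconditionally for a small number of variables (\cite{AF26}).

\subsection{The Frobenius as an endomorphism}
One can let $p$ grow without losing inseparability and wild ramification, by treating $x\mapsto x^q$ as a function symbol $\sigma$. The limit objects are valued fields of residue characteristic zero with an \emph{$\omega$-increasing} endomorphism. Hrushovski \cite{Hru04} introduced them and proved a uniformization theorem for the analogue of curves. Their model theory was developed by Durhan \cite{Azg10} and by Dor and Hrushovski \cite{DH22} for surjective $\sigma$. Dor and Halevi \cite{DH23} then treated the limit of separably closed valued fields, and Ramello \cite{Ram24}, extending \cite{DO15}, proved relative quantifier elimination for non-surjective endomorphisms.

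In the models of all these theories, $\sigma$ is still onto on the residue field and on the value group. This leaves out the limits of function fields and of $\F_p\lau{t}$, which is where the two problems above live.

\subsection{Beyond inversive residue fields}
We prove a structure theorem which needs no surjectivity and no closure hypothesis. The separability assumption in it (see Assumption~\ref{ass}) is automatic if $\sigma(k)=k$, or if $k$ is the residue field.

\begin{mtheorem}[Theorem~\ref{main}]\label{thmA}
Let $(K,v,\sigma)$ be an $\omega$-increasing valued difference field, and let $k$ be a trivially valued difference subfield of characteristic zero over which the residue field is $\sigma$-separable. Let $x$ be a finite tuple in $K^\times$, and let $e=\trdeg(k(x,\sigma x)/k(\sigma x))$. Then $x$ extends to a tuple $a$ in $k(x)^\times$, and $(a,\sigma a)$ extends to a tuple $u$ in $k(x,\sigma x)^\times$, with the following property. There are Laurent polynomials over $k$ vanishing at $u$ whose initial forms have an invertible Jacobian matrix, at the leading terms of $u$, with respect to all entries of $u$ other than $\sigma a$ and at most $e$ further ones.
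\end{mtheorem}

The Frobenius has zero differential, so this is a smoothness criterion for the Frobenius specializations.

\subsection{Consequences}
Let $k$ be a field of characteristic $p$, and let $q>1$ be a power of $p$. We say that a polynomial in $X=(X_1,\dots,X_n)$ has \emph{$q$-complexity at most $N$} if $n\leq N$ and it can be written as
\[
    P\big(X,X^q,\dots,X^{q^N}\big),\qquad P\text{ a polynomial over $k$ of total degree at most }N.
\]

\begin{mtheorem}[Corollary~\ref{LU}]\label{thmB}
For every $N$ there is $p_0(N)$ with the following property. Let $k$ be a perfect field of characteristic $p>p_0(N)$, let $q>1$ be a power of $p$, and let $V$ be an irreducible component of a closed subset of $\A^n_k$ defined by polynomials of $q$-complexity at most $N$. Then every valuation of $k(V)/k$ centered on $V$ admits local uniformization. The same holds for imperfect $k$, along valuations whose residue field is separable over $k$.
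\end{mtheorem}

The theorem applies in any dimension to the purely inseparable and Artin--Schreier hypersurfaces
\[
    Z^q=f(X,X^q),\qquad Z^q-g(X,X^q)^{q-1}Z=f(X,X^q),
\]
with $f$ and $g$ of bounded degree. Their multiplicities may be $q$, and the valuation may have defect.

\begin{mtheorem}[Theorem~\ref{H10}]\label{thmC}
Let $\F$ be a finite field of characteristic $p>p_0(N)$. There is an algorithm deciding whether a system of equations of $q$-complexity at most $N$ and of arbitrary polynomial inequations, all with coefficients in $\F(t)$, has a solution in $\F\lau{t}$.
\end{mtheorem}

These statements are asymptotic. We do not prove local uniformization for all varieties in a fixed characteristic, we do not patch the local models into a global resolution, and we do not estimate $p_0(N)$.

\subsection{The method}
Forgetting $\sigma$, one can uniformize $k(x,\sigma x)$ over $k(\sigma x)$ by characteristic zero methods. This introduces finitely many constants $\sigma(c)$. The elements $c$ must then be uniformized too, which introduces new constants, and so on. We show that each round can be confined to strictly smaller archimedean classes of the value group than the previous one. The field $k(x,\sigma x)$ has only finitely many classes, so the process stops.

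Several ingredients come from elsewhere. Uniformizing by a re-embedding followed by a toric map is the approach of Teissier \cite{Tei14}. Key polynomials go back to MacLane \cite{Mac36}, and we use them in the form of \cite{NS18}. Induction along coarsenings is the strategy of Novacoski and Spivakovsky \cite{NS14}. The passage from Theorem~\ref{thmB} to Theorem~\ref{thmC} follows \cite{DS03} and \cite{ADF23}.

\subsection{The road ahead}
\begin{itemize}
    \item Section~\ref{sec:prelim} introduces initial forms and the two notions we work with, tight and \'etale tuples.
    \item Section~\ref{sec:key} proves a relative form of Zariski's theorem in which all new coordinates are polynomials in the old ones.
    \item Section~\ref{sec:setup} explains how tuples behave under $\sigma$ and under a change of coarsening.
    \item Section~\ref{sec:main} proves the uniformization theorem and specializes it to the Frobenius.
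\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Throughout, $k$ is a field, $K$ is an extension of $k$, and all valuations are trivial on $k$. The definitions make sense in any characteristic. Outside Lemma~\ref{toric} and the Frobenius specializations in Section~\ref{sec:main}, we assume that $k$ has characteristic zero.

\subsection{Notation}
For a valuation $v$ on $K$, let $\gr_vK=\bigoplus_\gamma\{v\geq\gamma\}/\{v>\gamma\}$. This is a graded domain. Its non-zero homogeneous elements are the leading terms $\rv_v(c)$ of the elements $c\in K^\times$, and they are invertible.

A \emph{tuple} is a finite family of \emph{non-zero} elements of $K$. Entries may be repeated, and a subtuple $b\subseteq a$ is given by a subset of the index set. We write $|a|$ for the length of $a$.

\subsection{Initial forms}
To a tuple $a$ we attach the Laurent polynomial ring $k[X_a^{\pm}]$, with one variable for each entry. It is graded by giving each variable the value of its entry as weight. The \emph{initial form} $\ini_vf$ of $f\neq0$ is the sum of its terms of least weight. We use the following notation.
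\begin{itemize}
    \item $I(a)$ is the ideal of \emph{relations}, that is, of those $f$ with $f(a)=0$.
    \item $\ini_vI(a)$ is the ideal generated by the initial forms of relations. Each of its non-zero homogeneous elements is the initial form of a relation.
    \item $J_v(a)$ is the kernel of the map $k[X_a^\pm]\to\gr_vK$ sending $X_a$ to $\rv_v(a)$. It is a homogeneous prime ideal containing $\ini_vI(a)$. A homogeneous $f$ lies in it exactly when $v(f(a))$ exceeds the weight of $f$.
    \item $d_v(a)=\trdeg(k(\rv_v a)/k)$.
\end{itemize}
If $w$ is a coarsening of $v$, then $v$-homogeneous polynomials are $w$-homogeneous, and $\ini_vf=\ini_v\ini_wf$. Hence
\begin{equation}\label{refine}
    f\in\ini_wI(a)\text{ non-zero and $w$-homogeneous}\ \Longrightarrow\ \ini_vf\in\ini_vI(a).
\end{equation}

\subsection{Tight tuples}
\begin{definition}
Let $a\subseteq b$ be tuples. We say that $a$ is \emph{$v$-tight in $b$} if $J_v(a)\subseteq\ini_vI(b)$. A \emph{$v$-combination} of $a$ is an element $P(a)$, where $P\in k[X_a^\pm]$ is $v$-homogeneous and $P\notin J_v(a)$.
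\end{definition}

Thus $a$ is tight in $b$ if every relation among the leading terms of $a$ comes from a true relation on $b$. This persists when $b$ is enlarged.

\begin{lemma}\label{basic}
Let $a$ be a tuple.
\begin{enumerate}
    \item If $P\in J_v(a)$ is homogeneous, then $P\in\ini_vI(a,P(a))$, where the last entry is omitted if it is zero.
    \item Suppose that $a$ is $v$-tight in $b$, and that an entry $h$ of $b$ is a $v$-combination of $a$. Then $(a,h)$ is $v$-tight in $b$, and $d_v(a,h)=d_v(a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Either $P$ is a relation, or the relation $X-P$ on $(a,P(a))$ has initial form $-P$.

(2) Write $h=P(a)$, so that $X_h-P$ is a homogeneous relation. The quotient of $k[X_a^\pm,X_h^\pm]$ by $J_v(a)$ and $X_h-P$ is the localization of $k[\rv_v(a)^{\pm1}]$ at $\rv_v(h)$, which embeds in $\gr_vK$. So $J_v(a)$ and $X_h-P$ generate $J_v(a,h)$.
\end{proof}

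\subsection{\'Etale tuples}
Jacobian matrices of subsets of $J_v(a)$ are always evaluated at $\rv_v(a)$, and ranks are computed over $\Frac(\gr_vK)$.

\begin{definition}
Let $b\subseteq a$. A subset of $J_v(a)$ has \emph{full rank over $b$} if its Jacobian matrix with respect to the variables $X_{a\setminus b}$ has rank $|a\setminus b|$. We say that $a$ is \emph{$v$-\'etale over $b$} if $\ini_vI(a)$ has full rank over $b$.
\end{definition}

In that case we can select $|a\setminus b|$ relations whose initial forms have an invertible Jacobian matrix with respect to $X_{a\setminus b}$. Full rank persists when $b$ is enlarged. \'Etaleness is transitive: if $a$ is \'etale over $(c,y)$, and a tuple $a'\supseteq c$ is \'etale over $b$, then the union of $a$ and $a'$ along $c$ is \'etale over $(b,y)$. Indeed, the relevant matrix is block triangular.

We will use the usual Jacobian criterion, which holds because every field extension of $k$ is separable.

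\begin{fact}\label{jac}
Let $J=J_v(a)$.
\begin{enumerate}
    \item The Jacobian matrix of $J$ has rank $|a|-d_v(a)$. A subset of $J$ whose Jacobian matrix has this rank generates $J$ after localization at $J$.
    \item If $b\subseteq a$ and $\rv_v(a)$ is algebraic over $k(\rv_v b)$, then $J$ has full rank over $b$.
\end{enumerate}
\end{fact}

\subsection{Valued difference fields}
Let $\sigma$ be an endomorphism of the valued field $(K,v)$. We also write $\sigma$ for the induced maps on the value group and on the residue field $k_K$. Recall that $\sigma$ is \emph{$\omega$-increasing} if $\sigma(\gamma)>n\gamma$ for all $\gamma>0$ and all $n\in\mathbb N$. For a Laurent polynomial $f$, we let $f^\sigma$ be the result of applying $\sigma$ to its coefficients.

\begin{assumption}\label{ass}
Whenever we write $(K,v,\sigma)$, we assume that $\sigma$ is $\omega$-increasing, that $\sigma(k)\subseteq k$, and that $k_K$ is \emph{$\sigma$-separable} over $k$. The last condition means that $k$ and $\sigma(k_K)$ are linearly disjoint over $\sigma(k)$.
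\end{assumption}

It follows that if $\alpha_1,\dots,\alpha_m\in k$ are linearly independent over $\sigma(k)$, then
\begin{equation}\label{sep}
    v\Big(\sum_i\alpha_i\sigma(c_i)\Big)=\min_i v(\sigma(c_i))\qquad\text{for all }c_1,\dots,c_m\in K.
\end{equation}
To see this, divide the $c_i$ by one of least value and take residues. The same equality then holds for every coarsening of $v$.

\section{Key polynomials and toric charts}\label{sec:key}

There is no endomorphism in this section. Its two results together amount to Zariski's theorem. We give proofs because we need a relative statement which stays inside a given ring.

\subsection{Key polynomials}
Let $k\subseteq E\subseteq K$ be a subfield, let $\theta\in K$, and extend $v$ to an algebraic closure of $K$. For a non-constant $f\in E[Y]$, put
\[
    \eps(f)=\max\{v(\theta-\beta)\mid f(\beta)=0\}.
\]
For a non-zero constant $f$, put $\eps(f)=-\infty$. Note that $\eps(f)=\infty$ exactly when $f(\theta)=0$.

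A non-constant $g$ is a \emph{key polynomial} if $\eps(f)<\eps(g)$ for all non-zero $f$ with $\deg f<\deg g$. Given finitely many non-zero polynomials, not all constant, there is a key polynomial $g$ whose $\eps$ is at least theirs and whose degree is at most the largest of theirs: take $g$ of least degree subject to the first condition.

Let $g$ be a key polynomial with $g(\theta)\neq0$. Expand a non-zero $f\in E[Y]$ as $f=\sum_ir_ig^i$ with $\deg r_i<\deg g$. Then
\[
    \Phi_f=X_f-\sum_iX_{r_i}X_g^i
\]
is a relation among the values of $f$, $g$ and the $r_i$ at $\theta$. Here we omit the terms with $r_i=0$, and we omit $X_f$ if $f(\theta)=0$.

\begin{lemma}\label{expansion}
With this notation:
\begin{enumerate}
    \item if $\eps(f)\leq\eps(g)$, then $X_f$ occurs in $\ini_v\Phi_f$;
    \item if $\eps(f')\leq\eps(g)<\eps(f)$, where $f'$ is the derivative of $f$, then $X_f$ does not occur in $\ini_v\Phi_f$, and $\partial(\ini_v\Phi_f)/\partial X_g$ does not vanish at the leading terms.
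\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho=\eps(g)$. For non-zero $h\in E[Y]$, write $h(\theta+Z)=\sum_jh_jZ^j$ and put $v_\rho(h)=\min_j(v(h_j)+j\rho)$. Let $\widetilde h=\sum\rv_v(h_j)Z^j$, the sum being over those $j$ at which the minimum is attained. Then $v_\rho$ is a Gauss valuation, and $\widetilde h$ is the corresponding leading term. Factoring $h$ into linear factors shows two things:
\begin{itemize}
    \item $\widetilde h$ is constant if and only if $\eps(h)<\rho$;
    \item $\widetilde h(0)\neq0$ if and only if $\eps(h)\leq\rho$, if and only if $v_\rho(h)=v(h(\theta))$.
\end{itemize}
So each $\widetilde{r_i}$ is the constant $\rv_v(r_i(\theta))$, while $\widetilde g$ is non-constant with $\widetilde g(0)=\rv_v(g(\theta))$. The polynomials $\widetilde{r_i}\,\widetilde g^{\,i}$ have distinct degrees, so they cannot cancel. Therefore
\[
    v_\rho(f)=\min_iv\big(r_i(\theta)g(\theta)^i\big),\qquad \widetilde f=\sum_{i\in I}\widetilde{r_i}\,\widetilde g^{\,i},
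\]
where $I$ is the set of indices at which the minimum is attained.

In case (1) we have $v(f(\theta))=v_\rho(f)$, as required. In case (2) we have $v(f(\theta))>v_\rho(f)$, so $\ini_v\Phi_f=-\sum_{i\in I}X_{r_i}X_g^i$. Moreover $\widetilde f$ vanishes at $0$, so it is non-constant. As the residue characteristic is zero, $d\widetilde f/dZ$ is then the leading term of $f'$, which does not vanish at $0$. By the chain rule, $\sum_{i\in I}i\,\widetilde{r_i}\,\widetilde g(0)^{i-1}\neq0$.
\end{proof}

\begin{lemma}\label{lower}
Let $f$ be a key polynomial, and let $S$ be a finite set of non-zero polynomials of degree less than $\deg f$. Then the values of $S$ at $\theta$ extend to a tuple $b$ in $E[\theta]$, with a subtuple $c$ in $E$, such that the following holds. There are relations on $(b,f(\theta))$ whose initial forms involve only $X_b$ and, as a subset of $J_v(b)$, have full rank over $c$. The entry $f(\theta)$ is omitted if it is zero.
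\end{lemma}
\begin{proof}
We argue by induction on $\deg f$. If $\deg f=1$, take $b=c=S$.

Otherwise, choose a key polynomial $g$ with $\deg g<\deg f$ and $\eps(g)\geq\eps(s)$ for all $s\in S\cup\{f'\}$. Then $\eps(g)<\eps(f)$. Apply the induction hypothesis to $g$ and to the non-zero coefficients in the $g$-adic expansions of the members of $S\cup\{f\}$. This gives $b_1$, $c$, and some relations whose initial forms involve only $X_{b_1}$. Put $b=(b_1,g(\theta),S(\theta))$, and add the relations $\Phi_f$ and $\Phi_s$ for $s\in S$.

By Lemma~\ref{expansion}, none of the initial forms involves $X_f$. Group the variables as $b_1\setminus c$, then $g(\theta)$, then $S(\theta)$. The Jacobian matrix is then block triangular, and its diagonal blocks have full rank by the induction hypothesis, Lemma~\ref{expansion}(2) and Lemma~\ref{expansion}(1) respectively.
\end{proof}

\subsection{Relative uniformization}
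\begin{proposition}\label{relative}
Let $R'\subseteq R\subseteq K$ be $k$-subalgebras, with $R$ finitely generated over $R'$. Every tuple in $R$ extends to a tuple in $R$ which is $v$-\'etale over a subtuple $(c,y)$, where $c$ lies in $R'$ and $|y|\leq\trdeg(R/R')$.
\end{proposition}
\begin{proof}
By transitivity and induction on the number of generators, we may assume that $R=R'[\theta]$. Let $E=\Frac(R')$, and write the given tuple as $S(\theta)$ with $S\subseteq E[Y]$. We first find a tuple in $E[\theta]$, with $c$ in $E$.

If $\theta$ is algebraic over $E$, its minimal polynomial $f$ is a key polynomial, and we may assume that the members of $S$ have smaller degree. Lemma~\ref{lower} gives the tuple, with $y$ empty.

If $\theta$ is transcendental, choose a key polynomial $g$ with $\eps(g)\geq\eps(s)$ for all $s\in S\cup\{Y\}$. Apply Lemma~\ref{lower} to $g$ and to the non-zero coefficients in the $g$-adic expansions of the members of $S$, obtaining $b$ and $c$. By Lemma~\ref{expansion}(1), the tuple $(b,g(\theta),S(\theta))$ is \'etale over $(c,g(\theta))$.

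Finally, write each new entry as a fraction with denominator in $R'$ and numerator in $R$, or in $R'$ for the entries of $c$. Replace the entry by its numerator, and add the denominator to $c$. The relations change by a monomial substitution which preserves weights and rescales the relevant columns of the Jacobian matrix.
\end{proof}

\subsection{Toric charts}
\begin{fact}[{\cite[Lemma 4.2]{KK05}}]\label{perron}
Given finitely many non-negative elements of a finitely generated ordered abelian group, there is a basis of positive elements in which they all have non-negative coordinates.
\end{fact}

\begin{definition}
A \emph{chart} for $(K,v)$ consists of a smooth integral $k$-algebra $B$, a $k$-algebra map $\varphi\colon B\to\cO_K$, and elements $s_1,\dots,s_r\in B$, such that $s=(s_1,\dots,s_r)\colon\Spec B\to\A^r_k$ is smooth and $0<v(\varphi(s_i))<\infty$ for all $i$. We write $B[1/s]$ for $B[1/(s_1\cdots s_r)]$. An element $h\in B[1/s]$ is \emph{monomial} if it is a unit of $B$ times a Laurent monomial in $s$, and the exponents are non-negative in case $v(\varphi(h))\geq0$.
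\end{definition}

\begin{lemma}[any characteristic]\label{toric}
Let $b$ be a tuple, and let $g_1,\dots,g_m$ be relations on $b$ whose initial forms have a Jacobian matrix of rank $m$. Then there is a chart with $\dim B=|b|-m$ such that $\Spec B[1/s]$ is an open subscheme of $\{g_1=\dots=g_m=0\}\subseteq\Gm^{|b|}$, the map $\varphi$ is the point $b$, and all the coordinates $X_b$ are monomial.
\end{lemma}
\begin{proof}
Let $M$ be the group of Laurent monomials in $X_b$, and let $M_0$ be the subgroup of those of weight zero. Write $M=M_0\times M_1$, so that the weight is injective on $M_1$. Dividing each $g_j$ by a monomial, we may assume that its least weight is zero.

Apply Fact~\ref{perron} to the $M_1$-components of the monomials in the $g_j$ and of the variables of non-negative weight. This gives a basis $s_1,\dots,s_r$ of $M_1$. Evaluation at $b$ maps $A=k[M_0][s_1,\dots,s_r]$ to $\cO_K$. Each $g_j$ lies in $A$ and is congruent modulo $(s_1,\dots,s_r)$ to $\ini_vg_j\in k[M_0]$.

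The rank of a Jacobian matrix is unchanged by a monomial change of coordinates. So at the center of $v$, the $g_j$ have a Jacobian matrix of rank $m$ with respect to a basis of $M_0$. Hence $A/(g_1,\dots,g_m)$ is smooth over $k[s_1,\dots,s_r]$ at the center, of total dimension $|b|-m$. Let $\Spec B$ be a small enough affine neighbourhood of the center.
\end{proof}

\section{Setting up the uniformization theorem}\label{sec:setup}

Fix $(K,v,\sigma)$ and a tuple $x$. Put $F_0=k(x)$ and $F_1=k(x,\sigma x)$, with value groups $\Gamma_0\subseteq\Gamma_1$. As $F_1$ has finite transcendence degree over $k$, the group $\Gamma_1$ has finitely many convex subgroups. In this section, a \emph{coarsening} is a coarsening of the restriction of $v$ to $F_1$.

\subsection{Moving along $\sigma$}
Let $w$ be the coarsening given by a convex subgroup $\Delta\subseteq\Gamma_1$. We let $w^-$ be the coarsening given by the convex hull $\Delta^-$ of $\{\gamma\in\Gamma_0\mid\sigma\gamma\in\Delta\}$. Then $\sigma$ induces an order-preserving injection of $w^-(F_0^\times)$ into $w(F_1^\times)$.

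\begin{lemma}\label{descent}
If $w\neq v$, then $w^-$ is strictly finer than $w$.
\end{lemma}
\begin{proof}
Let $\delta>0$ lie in the largest archimedean class of $\Delta$. If $0<\gamma\in\Gamma_0$ and $\sigma\gamma\in\Delta$, then $\sigma\gamma\leq n\delta$ for some $n$. Since $\sigma$ is $\omega$-increasing, every integer multiple of $\gamma$ is smaller than $\delta$. So $\Delta^-\subseteq\Delta$ and $\delta\notin\Delta^-$.
\end{proof}

This is the only place where we use that $\sigma$ is $\omega$-increasing.

\begin{lemma}\label{transport}
Let $a\subseteq a^+$ be tuples in $F_0$.
\begin{enumerate}
    \item Every $w$-homogeneous $P\in k[X_{\sigma a}^\pm]$ can be written as $\sum_i\alpha_iP_i^\sigma$, where the $\alpha_i\in k$ are linearly independent over $\sigma(k)$, and the $P_i\in k[X_a^\pm]$ are $w^-$-homogeneous of the same weight. Moreover, $P\in J_w(\sigma a)$ if and only if every $P_i$ lies in $J_{w^-}(a)$.
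    \item If $a$ is $w^-$-tight in $a^+$, then $\sigma a$ is $w$-tight in $\sigma a^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Expand the coefficients of $P$ in a basis of their $\sigma(k)$-span. Two monomials have the same $w$-weight at $\sigma a$ exactly when they have the same $w^-$-weight at $a$, so the $P_i$ are as stated. The last claim is \eqref{sep}, applied to $P(\sigma a)=\sum_i\alpha_i\sigma(P_i(a))$.

(2) If $f$ is a relation on $a^+$, then $f^\sigma$ is a relation on $\sigma a^+$, and $\ini_w(f^\sigma)=(\ini_{w^-}f)^\sigma$. Now apply (1).
\end{proof}

\subsection{Refining the valuation}
The next lemma uniformizes at a finer valuation while adding only combinations for the coarser one.

\begin{lemma}\label{graded}
Let $w'$ be a coarsening which is finer than $w$, and let $u'\subseteq u$ be tuples in $F_1$. There is a tuple $u_1$, obtained from $u$ by adding $w$-combinations of $u$, with subtuples $c$ and $y$, such that:
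\begin{enumerate}
    \item $\rv_w(c)$ lies in $k[\rv_w(u')^{\pm1}]$, and $|y|\leq d_w(u)-d_w(u')$;
    \item the $w'$-initial forms of the $w$-homogeneous elements of $J_w(u_1)$ have full rank over $(c,y)$, as a subset of $J_{w'}(u_1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $h\in F_1^\times$, the leading term $\rv_w(h)$ determines $\rv_{w'}(h)$. Assign to a non-zero element of $\gr_wF_1$ the $w'$-value of its lowest homogeneous component. This defines a valuation on $L=\Frac(\gr_wF_1)$, again denoted by $w'$, and $\gr_{w'}L=\gr_{w'}F_1$.

Apply Proposition~\ref{relative} in $(L,w')$ to the graded rings $R'=k[\rv_w(u')^{\pm1}]$ and $R=k[\rv_w(u)^{\pm1}]$ and to the tuple $\rv_w(u)$. We obtain a tuple $b$ in $R$ which is $w'$-\'etale over some $(c,y)$.

Let $b_0$ consist of the lowest homogeneous components of the entries of $b$. These still lie in $R$, those coming from $c$ lie in $R'$, and $\rv_{w'}(b_0)=\rv_{w'}(b)$. Let $f$ be a relation on $b$, multiplied by a monomial so as to be a polynomial. The part $f_0$ of $f$ of least $w$-weight at $b_0$ is a relation on $b_0$, and $\ini_{w'}f_0=\ini_{w'}f$. So the $w'$-initial forms of the $w$-homogeneous relations on $b_0$ have full rank over $(c,y)$.

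Each entry of $b_0$ is the $w$-leading term of a $w$-combination of $u$. Lift $b_0$ in this way to a tuple $u_1\supseteq u$, and keep the names $c$ and $y$ for the corresponding subtuples. Then $J_w(u_1)$ is the ideal of relations on $b_0$, and $\rv_{w'}(u_1)=\rv_{w'}(b_0)$.
\end{proof}

\subsection{From full rank to tightness}
\begin{lemma}\label{tighten}
Let $u'\subseteq u\subseteq b$ be tuples in $F_1$, and let $y\subseteq u$. Suppose that the ideal $\mathfrak a=\ini_wI(b)\cap k[X_u^\pm]$ contains $J_w(u')$ and has full rank over $(u',y)$. Then there are a tuple $z$ in $F_1$ and a $w$-combination $h$ of $u$ such that $u$ is $w$-tight in $(b,z,h)$ and
\[
    |z|+d_w(u)-d_w(u')\leq|y|.
\]
\end{lemma}
\begin{proof}
Let $J=J_w(u)$, which contains $\mathfrak a$. The elements of $J_w(u')$ involve only the variables $X_{u'}$. By Fact~\ref{jac}(1), the Jacobian matrix of $\mathfrak a$ therefore has rank at least
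\[
    \big(|u|-|u'|-|y|\big)+\big(|u'|-d_w(u')\big),
\]
while that of $J$ has rank $|u|-d_w(u)$. So by adding at most $|y|-d_w(u)+d_w(u')$ homogeneous elements $P_j\in J$ to $\mathfrak a$, we obtain a homogeneous ideal $\mathfrak b$ which agrees with $J$ after localization at $J$. Let $z$ consist of the non-zero elements among the $P_j(u)$. By Lemma~\ref{basic}(1), $\mathfrak b\subseteq\ini_wI(b,z)$.

The ideal $(\mathfrak b:J)$ is homogeneous and is not contained in $J$. Choose a homogeneous $Q\notin J$ with $QJ\subseteq\mathfrak b$, and put $h=Q(u)$. Then $X_h-Q$ is a homogeneous relation, so $X_hJ\subseteq\ini_wI(b,z,h)$. Since $X_h$ is invertible, we are done.
\end{proof}

\section{The uniformization theorem and the Frobenius}\label{sec:main}

\subsection{The uniformization theorem}
We keep the notation of Section~\ref{sec:setup}, and put $e=\trdeg(F_1/k(\sigma x))$.

\begin{theorem}\label{main}
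There are a tuple $a\supseteq x$ in $F_0$ and a tuple $u$ in $F_1$, containing $a$ and $\sigma a$ as disjoint subtuples, such that $u$ is $v$-\'etale over $(\sigma a,y)$ for some $y\subseteq u\setminus\sigma a$ with $|y|\leq e$.
\end{theorem}

\begin{proof}
Let $w$ be a coarsening. A \emph{frame at $w$} consists of tuples $x\subseteq a\subseteq a^+$ in $F_0$ and tuples $u,z$ in $F_1$ such that, with $u^+=(u,\sigma(a^+\setminus a),z)$:
\begin{itemize}
    \item[(F1)] $a^+$ and $\sigma a$ are disjoint subtuples of $u$;
    \item[(F2)] $a$ is $w^-$-tight in $a^+$;
    \item[(F3)] $u$ is $w$-tight in $u^+$;
    \item[(F4)] $|z|+d_w(u)-d_w(\sigma a)\leq e$.
\end{itemize}
We construct a frame at $v$, starting from the trivial valuation.

\begin{itemize}
\item[\textsc{step 0.}] \textit{There is a frame at the trivial valuation.}\\
If $w$ is trivial, then $w^-$ is trivial on $F_0$, and for a trivial valuation every tuple is tight in itself. Take $a=a^+=x$, $u=(x,\sigma x)$, and $z$ empty. \hfill$\blacksquare^0$
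\end{itemize}

Now suppose that we have a frame at $w\neq v$. Put $w'=w^-$ and $w''=(w')^-$. In Steps 1 to 4 we build a frame at $w'$.

\begin{itemize}
\item[\textsc{step 1.}] \textit{Uniformizing $u$ at $w'$.}\\
Apply Lemma~\ref{graded} to $\sigma a\subseteq u$, obtaining $u_1$, $c$ and $y$. By (F4), we have $|z|+|y|\leq e$. \hfill$\blacksquare^1$

\item[\textsc{step 2.}] \textit{Replacing $c$ by elements of $\sigma(F_0)$.}\\
Let $c_0$ be an entry of $c$, and write $\rv_w(c_0)=P(\rv_w(\sigma a))$ with $P$ homogeneous. Decompose $P=\sum_i\alpha_iP_i^\sigma$ as in Lemma~\ref{transport}(1). We may discard those $P_i$ which lie in $J_{w'}(a)$. Then each $P_i(a)$ is a $w'$-combination of $a$, and each $\sigma(P_i(a))$ is a $w$-combination of $\sigma a$. Doing this for all entries of $c$, let $a_1$ be $a$ extended by the elements $P_i(a)$, and let $u_2$ be $u_1$ extended by the elements $\sigma(P_i(a))$. Thus $\sigma a_1\subseteq u_2$.

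The polynomial $X_{c_0}-\sum_i\alpha_iX_{\sigma(P_i(a))}$ is a homogeneous element of $J_w(u_2)$. By \eqref{sep}, $w'(c_0)=\min_iw'(\sigma(P_i(a)))$, so $X_{c_0}$ occurs in its $w'$-initial form. Together with Step 1, this shows that the $w'$-initial forms of the homogeneous elements of $J_w(u_2)$ have full rank over $(\sigma a_1,y)$.

By (F3) and Lemma~\ref{basic}(2), $u_2$ is $w$-tight in $b=(u_2,\sigma(a^+\setminus a),z)$. So by \eqref{refine}, all these initial forms lie in $\ini_{w'}I(b)$. \hfill$\blacksquare^2$

\item[\textsc{step 3.}] \textit{Making $a_1$ tight at $w''$, using only $w'$-combinations.}\\
By (F2) and Lemma~\ref{basic}(2), $a_1$ is $w'$-tight in $(a^+,a_1\setminus a)$. Choose finitely many $w''$-homogeneous generators $f$ of $J_{w''}(a_1)$. Each of them is $w'$-homogeneous, and there are two cases.

If $f\in J_{w'}(a_1)$, then $f\in\ini_{w''}I(a^+,a_1\setminus a)$, by tightness and \eqref{refine}. Otherwise $f(a_1)$ is a $w'$-combination of $a_1$. Let $r$ be the tuple of these combinations, and put
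\[
    a_1^+=(a^+,a_1\setminus a,r).
\]
By Lemma~\ref{basic}(1), $a_1$ is $w''$-tight in $a_1^+$. By Lemma~\ref{transport}(2), $\sigma a_1$ is then $w'$-tight in $\sigma a_1^+$. \hfill$\blacksquare^3$

\item[\textsc{step 4.}] \textit{The frame at $w'$.}\\
Let $b_1=(u_2,\sigma(a_1^+\setminus a_1),z)$, which contains both $b$ and $\sigma a_1^+$. By Steps 2 and 3, Lemma~\ref{tighten} applies at $w'$ to $\sigma a_1\subseteq u_2\subseteq b_1$. It gives a tuple $z_1$ and a $w'$-combination $h$ of $u_2$ such that $u_2$ is $w'$-tight in $(b_1,z_1,h)$ and
\[
    |z_1|+d_{w'}(u_2)-d_{w'}(\sigma a_1)\leq|y|.
\]
It remains to bring the new elements of $F_0$ into the frame. Put
\[
    u_3=(u_2,\ h,\ a_1\setminus a,\ r).
\]
Since $a\subseteq u\subseteq u_2$, each entry added here is a $w'$-combination of earlier entries. So by Lemma~\ref{basic}(2), $u_3$ is $w'$-tight in $(u_3,\sigma(a_1^+\setminus a_1),z,z_1)$, and $d_{w'}(u_3)=d_{w'}(u_2)$.

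Hence $a_1\subseteq a_1^+$, $u_3$ and $(z,z_1)$ satisfy (F3) at $w'$. Condition (F1) holds by construction, (F2) was obtained in Step 3, and (F4) follows from $|z|+|y|\leq e$. \hfill$\blacksquare^4$
\end{itemize}

There are finitely many coarsenings, so by Lemma~\ref{descent} we reach a frame $(a,a^+,u,z)$ at $v$.

\begin{itemize}
\item[\textsc{step 5.}] \textit{Conclusion.}\\
Choose $y_1\subseteq u$ whose leading terms form a transcendence basis of $k(\rv_vu)$ over $k(\rv_v\sigma a)$. By Fact~\ref{jac}(2), $J_v(u)$ has full rank over $(\sigma a,y_1)$. By (F3), it follows that $u^+$ is $v$-\'etale over $(\sigma a^+,y_1,z)$, and $|y_1|+|z|\leq e$ by (F4). The tuples $a^+$ and $u^+$ are as required. \hfill$\blacksquare^5$
\end{itemize}
This finishes the proof.
\end{proof}

\subsection{Specializing to the Frobenius}
From now on $k$ has positive characteristic, except inside the next proof.

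\begin{theorem}\label{special}
For every $N$ there is $p_0(N)$ with the following property. Let $k$ have characteristic $p>p_0(N)$, and let $q>1$ be a power of $p$. Let $\Sigma\subseteq\A^n_k$ be the zero set of a family of polynomials of $q$-complexity at most $N$, and let $h_1,\dots,h_N$ be further polynomials of $q$-complexity at most $N$. Let $(K,v)$ be a valued field over $k$ whose residue field is separable over $k$, and let $x\in\Sigma(K)$.

Then there are a chart $(B,\varphi,s)$ for $(K,v)$ and a morphism $\pi\colon\Spec B[1/s]\to\Sigma$ such that:
\begin{enumerate}
    \item $\pi$ sends the $K$-point $\varphi$ to $x$;
    \item $\pi$ is birational onto the closure of its image;
    \item each of $X_1,\dots,X_n,h_1,\dots,h_N$ pulls back under $\pi$ to zero or to a monomial element.
\end{enumerate}
\end{theorem}

\begin{proof}
Introduce new coordinates for the powers $X^{q^j}$ and for the $h_j$. This replaces $\Sigma$ by an isomorphic closed set. So we may assume that the equations have the form $f(X,X^q)=0$, with $n$ and $\deg f$ bounded, and that (3) concerns only the coordinates. The polynomials $f$ lie in a vector space of bounded dimension, so we may also assume that their number is bounded.

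Suppose that there are counterexamples $(k_i,q_i,\Sigma_i,K_i,v_i,x_i)$ whose characteristics tend to infinity. Take an ultraproduct along a non-principal ultrafilter, and let $\sigma$ be induced by the maps $c\mapsto c^{q_i}$. We obtain $(K,v,\sigma)$, a subfield $k$ of characteristic zero, and a point $x\in K^n$ satisfying the limit equations $f(x,\sigma x)=0$. Assumption~\ref{ass} holds: $\sigma$ multiplies values by an infinite integer, and $\sigma$-separability follows from MacLane's criterion in each factor.

\begin{itemize}
\item[\textsc{step 1.}] \textit{The data in characteristic zero.}\\
Apply Theorem~\ref{main} to the non-zero coordinates of $x$, obtaining $a$, $u$ and $y$. Let $b=u\setminus\sigma a$ and $m=|b|-|y|$. Choose relations $f_1,\dots,f_m$ on $u$ whose initial forms have an invertible Jacobian matrix with respect to $X_{b\setminus y}$.

Let $d=\trdeg(k(x)/k)$. By \eqref{sep}, $k$ and $\sigma(k(x))$ are linearly disjoint over $\sigma(k)$, so $k(\sigma x)$ also has transcendence degree $d$. Hence the local ring $\cO$ of $\A^{2n}_k$ at $(x,\sigma x)$, in coordinates $(X,X')$, is regular of dimension $2n-d-e$. Choose $G_1,\dots,G_{n-d}\in k[X]$ which vanish at $x$ and have independent differentials there. The $2(n-d)$ polynomials $G_j(X)$ and $G_j^\sigma(X')$ then have independent differentials at $(x,\sigma x)$. We complete them to generators of the maximal ideal of $\cO$ by polynomials $H_1,\dots,H_{d-e}$.

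Represent each entry of $u$ by a unit of $\cO$. For the non-zero coordinates of $x$, use the variables $X_j$. For the other entries of $a$, use rational functions $\tau(X)$, and for the entries of $\sigma a$, use the twists $\tau^\sigma(X')$ of the representatives of $a$. The following finitely many functions vanish at $(x,\sigma x)$:
\begin{equation}\label{list}
    \text{the $f(X,X')$, the $X_j$ with $x_j=0$, and the $f_j$ evaluated at the representatives.}
\end{equation}
Write each of them as an $\cO$-linear combination of the $G_j$, $G_j^\sigma$ and $H_j$. \hfill$\blacksquare^1$
\end{itemize}

These data consist of finitely many polynomial identities, inequations and comparisons of values. In particular, the Jacobian condition says that the value of a certain homogeneous Laurent polynomial at $u$ equals its weight. By {\L}o\'s's theorem, they descend to almost every factor. Fix such a factor and drop the index $i$. Now $\sigma a=a^q$.

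\begin{itemize}
\item[\textsc{step 2.}] \textit{The chart.}\\
Substitute $X_a^q$ for $X_{\sigma a}$ in $f_j$, obtaining a relation $g_j$ on $b$. This substitution preserves the weight of every monomial. It also commutes with differentiation in the variables $X_b$, since $X_a^q$ has zero differential. So the substituted initial forms still have a Jacobian matrix of rank $m$. In particular they are non-zero, and so they are the initial forms of the $g_j$.

Lemma~\ref{toric} now gives a chart with $\dim B=|y|\leq e$. Let $\pi\colon\Spec B[1/s]\to\A^n_k$ be given by the coordinates $X_b$ that correspond to the non-zero $x_j$, and by $0$ in the remaining places. Then (1) and (3) hold. \hfill$\blacksquare^2$

\item[\textsc{step 3.}] \textit{The morphism $\pi$ is birational onto a subvariety of $\Sigma$.}\\
Let $Y\subseteq\A^n_k$ be an irreducible component, containing the point $x$, of the zero set of the $n-e$ polynomials $G_j(X)$ and $H_j(X,X^q)$. By Krull's theorem, $\dim Y\geq e$. The polynomials $G_j^\sigma(X^q)=G_j(X)^q$ also vanish on $Y$. So after the substitution $X'=X^q$, the functions \eqref{list} vanish on a neighbourhood $Y^\circ$ of $x$ in $Y$.

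Hence $Y\subseteq\Sigma$. Moreover, after shrinking $Y^\circ$, the representatives of the entries of $b$ define a morphism $\iota\colon Y^\circ\to\Spec B[1/s]$ such that $\pi\circ\iota$ is the inclusion. Since $\dim Y\geq\dim B$ and $B$ is integral, $\iota$ is birational. So $\pi$ maps into $Y$, and is birational onto it. \hfill$\blacksquare^3$
\end{itemize}
Thus almost no factor is a counterexample, which is a contradiction.
\end{proof}

\subsection{Local uniformization}
\begin{corollary}\label{LU}
Let $k$, $q$, $\Sigma$ and $h_1,\dots,h_N$ be as in Theorem~\ref{special}, and let $V$ be an irreducible component of $\Sigma$. Let $v$ be a valuation of $k(V)/k$ which is centered on $V$ and whose residue field is separable over $k$. Then there is a birational morphism $W\to V$, with $W$ smooth over $k$, such that $v$ has a center on $W$. At this center, each $h_j$ which is non-zero on $V$ is a unit times a monomial in a regular system of parameters.
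\end{corollary}
\begin{proof}
Apply Theorem~\ref{special} to $K=k(V)$ and the generic point $x$ of $V$, and put $W=\Spec B$. The closure of the image of $\pi$ is an irreducible subset of $\Sigma$ containing $V$, so it equals $V$. By (1) and (2), $\varphi$ identifies $B$ with a subring of $\cO_K$ whose field of fractions is $K$.

The coordinates of $x$ lie in $\cO_K$, so by (3) the morphism $\pi$ extends to $W$. Finally, the $s_i$ vanish at the center and define a smooth morphism to $\A^r_k$, so they are part of a regular system of parameters.
\end{proof}

Over a perfect field every residue field is separable, so this proves Theorem~\ref{thmB}. In that case, finitely many models $W$ account for all valuations centered on $V$, because the Riemann--Zariski space is quasi-compact.

\subsection{Hilbert's tenth problem}
A field $\Lambda$ is \emph{large} if every smooth connected $\Lambda$-variety with a $\Lambda$-point has a Zariski dense set of $\Lambda$-points. Laurent series fields are large (\cite{Pop96}). By an \emph{$N$-system} over $k$, we mean a finite system of equations of $q$-complexity at most $N$, for some $q$, together with finitely many arbitrary polynomial inequations.

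\begin{corollary}\label{transfer}
Let $k$ have characteristic $p>p_0(N)$, and let $(K,v)$ be a valued field over $k$ whose residue field $\kappa$ is separable over $k$. An $N$-system over $k$ with a solution in $K$ has a solution in every large field $\Lambda\supseteq\kappa$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{special} to the solution $x$. The inequations hold at $x$, so they define a non-empty open subset $U$ of $\Spec B[1/s]$. The residue of $\varphi$ is a $\Lambda$-point of the smooth scheme $\Spec B$. The component of $\Spec(B\otimes_k\Lambda)$ through this point dominates $\Spec B$, and its $\Lambda$-points are dense. So $U$ has a $\Lambda$-point, whose image under $\pi$ is a solution.
\end{proof}

\begin{remark}
Suppose that $k$ is large and that $K$ has a $k$-rational place. Then an $N$-system over $k$ which is solvable in $K$ is solvable in $k$. Without a restriction on the system, this is the hypothesis (R4) of \cite{ADF23}, which is known when $k$ is perfect (\cite{Kuh04}). The case relevant to $\F_p\lau{t}$ is that of imperfect $k$. It is for this case that we allowed $\sigma(k)\neq k$ in Theorem~\ref{main}.
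\end{remark}

\begin{fact}[{a consequence of \cite[Theorem 1]{Gre66}}]\label{greenberg}
For a finite field $\F$, the $t$-adic henselization of $\F(t)$ is existentially closed in $\F\lau{t}$.
\end{fact}

\begin{theorem}\label{H10}
Let $\F$ be a finite field of characteristic $p>p_0(N)$. Let $T$ be the theory of henselian valued fields containing $\F(t)$, with residue field $\F$, in which $t$ has least positive value. An $N$-system over $\F(t)$ is solvable either in every model of $T$ or in none. In particular, it is decidable whether such a system has a solution in $\F\lau{t}$.
\end{theorem}
\begin{proof}
Suppose that the system is solvable in a model $(K,v)$ of $T$, which we may take to be $\aleph_1$-saturated. Let $w$ be the coarsening of $v$ given by the convex subgroup $\mathbb Z\cdot v(t)$. It is trivial on $k=\F(t)$. By saturation its residue field is $\F\lau{t}$, which is large and separable over $k$.

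By Corollary~\ref{transfer}, applied to $(K,w)$, the system is solvable in $\F\lau{t}$. By Fact~\ref{greenberg}, it is then solvable in the henselization of $\F(t)$, and hence in every model of $T$.

So $T$ proves either that the system is solvable or that it is not. As $T$ is recursively axiomatized and $\F\lau{t}\vDash T$, a search through all proofs from $T$ decides the question.
\end{proof}

\end{document}
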